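\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[subsection]
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Par}[Thm]{ }
\newtheorem{Rem}[Thm]{Remark}
\theoremstyle{remark}
\newtheorem{Ex}[Thm]{Example}
\numberwithin{equation}{Thm}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\bnu}{\bar{\nu}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{Nash multiplicities and resolution by normalized blow ups}
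\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Zariski resolved surface singularities by alternating normalization with the blow up of the singular points. We prove that, in characteristic zero, a procedure of this form works in every dimension if the centers carry weights.

The center is the largest weighted system of parameters that bounds from below the persistence of the Nash multiplicity along all arcs. Its exponents extend the multiplicity and Hironaka's order to an invariant of length $\dim X+1$. This invariant does not increase under normalization, and it drops after each normalized weighted blow up. The resulting resolution is canonical, passes only through normal Deligne--Mumford stacks, and is defined without an embedding and without any record of the previous steps.
\end{abstract}

\section*{Introduction}

Let $X$ be a variety of dimension $d$ over an algebraically closed field $k$ of characteristic zero. If $d=2$, there is a very simple way to resolve its singularities: normalize, blow up the singular points, and repeat. Zariski proved that this process stops \cite{Z}, and Lipman extended the result to all excellent surfaces \cite{Li}. The ambient space plays no role, every surface to be blown up is normal, and each step depends only on the surface at hand. We give a procedure with the same three features in arbitrary dimension.

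\subsubsection*{Normalization and constructive resolution}

In higher dimension, termination is proved by showing that an invariant decreases. Hironaka used the Hilbert--Samuel function \cite{Hir}. Abramovich, Temkin and W{\l}odarczyk \cite{ATW}, and independently McQuillan \cite{McQ}, found that no record of the previous steps is needed if one allows weighted blow ups and Deligne--Mumford stacks. Their invariant is attached to the ideal of $X$ in a smooth ambient space. Both invariants detect the embedding dimension, and both can increase when $X$ is normalized (Example \ref{ex:cubic}). Since blowing up destroys normality (Example \ref{ex:nonnormal}), the corresponding proofs of termination fail if one normalizes after each step.

The multiplicity does not have this defect. Villamayor showed in \cite{V} that it can replace the Hilbert--Samuel function, answering a question of Hironaka. He projects $X$ finitely onto a smooth $d$-dimensional scheme, and describes the points of highest multiplicity by a Rees algebra on that scheme. His algorithm uses smooth centers, keeps track of the exceptional divisors, and does not normalize. The behaviour of these Rees algebras under finite morphisms was studied by Abad, Bravo and Villamayor \cite{ABV}.

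\subsubsection*{Arcs}

An arc $\varphi$ through a point $\xi\in X$ has a \textit{Nash multiplicity sequence} $m_0\geq m_1\geq\ldots$, introduced by Lejeune-Jalabert \cite{LJ} and Hickel \cite{Hic}. Its first term is $\mult_\xi X$. The index $\rho(\varphi)$ at which it first drops is the \textit{persistence} of $\varphi$. Bravo, Encinas and Pascual-Escudero proved in \cite{BEP} that the persistence determines Hironaka's order $\ord^{(d)}_\xi(X)$. Their theorem can be stated as follows: $\ord^{(d)}_\xi(X)$ is the largest number $a$ such that
$$\rho(\varphi)\geq\lfloor a\cdot\ord(\varphi)\rfloor\quad\text{for all arcs $\varphi$ through $\xi$.}$$

\subsubsection*{Our results}

We allow the constant $a$ to depend on the direction. Let $x_1,\ldots,x_d$ generate a reduction of the maximal ideal of $\widehat{\cO}_{X,\xi}$, and let $1\leq a_1\leq\ldots\leq a_d\leq\infty$, the finite entries being rational. We say that $(x,a)$ is \textit{admissible} if
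$$\rho(\varphi)\geq\big\lfloor\min_i\ a_i\cdot\ord_t\varphi(x_i)\big\rfloor\quad\text{for all arcs $\varphi$ through $\xi$.}$$
Its \textit{center} is $(x_1^{a_1},\ldots,x_d^{a_d})$, taken up to integral closure.

\medskip
\noindent\textbf{\textit{Main Theorem (\ref{thm:main}):}} At every closed point $\xi\in X$ there is a unique admissible center whose exponents are lexicographically largest. These exponents define an upper semicontinuous function
$$\inv_X(\xi)=(\mult_\xi X,\,a_1,\ldots,a_d),$$
with values in a well ordered set, which does not increase under finite birational morphisms. If $X$ is singular, then the maximum locus of $\inv_X$ is smooth, the centers at its points glue, and the normalized weighted blow up $X'\to X$ at this center satisfies
$$\max\inv_{X'}<\max\inv_X.$$
In particular, finitely many normalized weighted blow ups resolve the singularities of $X$.
\medskip

The entry $a_1$ is Hironaka's order. Thus the inequality of \cite{BEP}, once it is weighted, defines a whole resolution algorithm. We also show that each blow up lowers the persistence of an arc by at least the order of the center along it (Proposition \ref{prop:budget}).

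The proof takes two results from the literature: the existence of transversal finite projections \cite{V}, and weighted principalization on smooth schemes \cite{ATW}. It is therefore not an independent proof of the existence of resolutions, and it says nothing about positive characteristic. The central new step is that admissible centers can be moved from any transversal projection to any other (Theorem \ref{thm:move}). Because of this, the centers found on the various smooth bases come from a single center on $X$.

Section 1 collects what we need on weighted centers and finite projections. In Section 2 we compute the persistence from a projection. Section 3 constructs the center at a point and states the main result. Its proof and some consequences are in Section 4.

\section{Rees algebras, weighted centers and projections}

Throughout, $k$ is algebraically closed of characteristic zero. A \textit{variety} is a reduced equidimensional scheme of finite type over $k$, and points are closed points. We write $\overline{I}$ for the integral closure of an ideal $I$, and refer to \cite{SH} for integral closures and multiplicities.

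\subsection{Weighted centers on smooth schemes}

\begin{Par}\label{par:weights}\textbf{Notation.}
An \textit{exponent vector} is a sequence $a=(a_1\leq\ldots\leq a_d)$ in $\mathbb{Q}_{>0}\cup\{\infty\}$. We order these vectors lexicographically, and identify $a$ with $(a,\infty)$. For a large integer $N$, we write $a^{(N)}$ for the vector obtained by replacing each $\infty$ with $N$.

Suppose that the finite entries of $a$ are $a_1,\ldots,a_c$, with $c\geq1$. Let $L$ be the least positive integer such that all the numbers
$$w_i=L/a_i,\qquad i=1,\ldots,c,$$
are integers, and let $q$ be the least common multiple of the $w_i$.
\end{Par}

Let $V$ be a smooth irreducible variety of dimension $d$. Let $v\in V$, and let $x=(x_1,\ldots,x_d)$ be a regular system of parameters of $\widehat{\cO}_{V,v}$. We denote by $\nu_{x,a}$ the monomial valuation that gives $x_i$ the value $1/a_i$.

For a Rees algebra $\cG=\cO_V[f_1W^{n_1},\ldots,f_rW^{n_r}]$ and a valuation $\nu$, put $\nu(\cG)=\min_l\nu(f_l)/n_l$. Taking for $\nu$ the order at $v$ gives $\ord_v\cG$, and $\Sing\cG$ is the set where $\ord_v\cG\geq1$. The pair $(x,a)$ is \textit{$\cG$-admissible} if $\nu_{x,a}(\cG)\geq1$.

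We use the principalization theorem of \cite{ATW} in the following form.

\begin{Thm}\label{thm:ATW}
Let $\cG$ be generated by nonzero elements of degrees between $1$ and $m$, and let $v\in\Sing\cG$.
\begin{enumerate}
\item Among the $\cG$-admissible pairs $(x,a)$ at $v$ there is a largest exponent vector $a=\inv_v\cG$. Its first entry is $\ord_v\cG$. All admissible pairs with this vector give the same valuation $\nu_{x,a}$.
\item The function $\inv\cG$ is compatible with smooth pull back. Its values lie in a well ordered set that depends only on $d$ and $m$.
\item Let $a=\inv_v\cG$. After shrinking $V$ around $v$, we have $\inv\cG\leq a$ on $\Sing\cG$, and the locus of equality is defined by functions $x_1,\ldots,x_c\in\cO(V)$ with independent differentials. At each point of that locus, they are the first $c$ members of an admissible pair $(x,a)$.
\item In the situation of (3), let $s$ be a variable, put $x_i'=x_is^{-w_i}$, and consider the smooth variety
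$$V_+=\Spec_V\cO_V[s,x_1',\ldots,x_c']\setminus\{x_1'=\ldots=x_c'=0\}.$$
The elements $(f_l\,s^{-Ln_l})W^{n_l}$ generate a Rees algebra $\cG_+$ on $V_+$, and $\inv\cG_+<a$ on $\Sing\cG_+$.
\end{enumerate}
\end{Thm}

\begin{proof}
Let $I=(f_1^{m!/n_1},\ldots,f_r^{m!/n_r})$. Then $(x,a)$ is $\cG$-admissible exactly when the center $(x_i^{m!a_i})$ is $I$-admissible. So (1), (2) and (3) are proved in \cite[Section 5]{ATW} for parameters in $\cO_{V,v}$. We explain how to allow formal parameters, and how to obtain (4).

Let $(x,a)$ be maximal among the algebraic admissible pairs, and let $(y,b)$ be a formal admissible pair. The pair $(y,b^{(N)})$ is admissible. Its exponents are finite, so the $y_i$ can be replaced by algebraic approximations without changing the valuation. Hence $b^{(N)}\leq a$ for all large $N$, and therefore $b\leq a$. If $b=a$, then $(x,a^{(N)})$ and $(y,a^{(N)})$ are both maximal for the algebra generated by $\cG$ and $\fm_v^NW$. Their valuations coincide, and we let $N\to\infty$.

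For (4), let $\mathcal H$ be the Rees algebra on $V\times\mathbb{A}^1$ generated by $\cG$ and $zW$, where $z$ is the new coordinate. Its singular locus is $\Sing\cG\times\{0\}$. We claim that $\inv\mathcal H=(1,\inv\cG)$ there. The inequality $\geq$ is clear. Let $(y_0,\ldots,y_d;\,b_0,\ldots,b_d)$ be a maximal $\mathcal H$-admissible pair, so that $b_0\geq 1$. Since $\nu_{y,b}(z)\geq1$, the linear part of $z$ involves only parameters with exponent $1$. We may thus assume that $b_0=1$ and
$$z=y_0\cdot(\text{unit})+h(y_1,\ldots,y_d),\qquad\nu_{y,b}(h)\geq1.$$
On $\{z=0\}$, the functions $y_1,\ldots,y_d$ are parameters, and $y_0$ is a multiple of $h$. Hence $(y_1,\ldots,y_d;\,b_1,\ldots,b_d)$ is $\cG$-admissible, which proves the claim.

The maximal center of $\mathcal H$ is therefore $(z,x_1^{a_1},\ldots,x_c^{a_c})$, and its reduced weights are $(L,w_1,\ldots,w_c)$. By \cite[Section 6]{ATW}, the invariant of the transform of $\mathcal H$ on the weighted blow up is everywhere smaller than $(1,a)$. The variety $V_+\times\mathbb{A}^1$, with last coordinate $z'=zs^{-L}$, is smooth over this blow up, and the transform pulls back to the algebra generated by $\cG_+$ and $z'W$. Thus $(1,\inv\cG_+)<(1,a)$.
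\end{proof}

The use of $V_+$ to present a weighted blow up is due to W{\l}odarczyk \cite{W} and to Quek and Rydh \cite{QR}.

\subsection{Finite projections and elimination algebras}

The results of this subsection are essentially those of \cite{V}, in the form that we will need.

Let $S$ be a regular domain containing $k$, with quotient field $K$. A \textit{cover of degree $m$} of $S$ is a finite, reduced, torsion free $S$-algebra $B$ of rank $m$. Each $\theta\in B$ has a characteristic polynomial
$$T^m+c_1(\theta)T^{m-1}+\ldots+c_m(\theta)\in S[T].$$
We have $B=S\oplus B_0$, where $B_0$ is the kernel of the trace. Choose $\theta_1,\ldots,\theta_r\in B_0$ generating $B$ as an $S$-algebra. The \textit{elimination algebra} is
$$\cE=S\big[c_j(\theta_l)W^j:\ 1\leq j\leq m,\ 1\leq l\leq r\big].$$
If $m\geq2$, some of these generators are nonzero, because $B$ is reduced.

For a valuation $\nu$ of $K$ with rational values which is nonnegative on $S$, put
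$$\bnu(\theta)=\min_j\ \nu(c_j(\theta))/j.$$
Extend $\nu$ to an algebraic closure $\overline K$. By the Newton polygon, $\bnu(\theta)$ is the minimum of $\nu(\sigma\theta)$ over the $m$ homomorphisms of $S$-algebras $\sigma:B\to\overline K$. In particular, $\{\bnu\geq\lambda\}$ is an integrally closed ideal of $B$ for every $\lambda$.

\begin{Lemma}\label{lem:trace}
We have $\nu(\cE)=\min_{\theta\in B_0}\bnu(\theta)$. In particular, $\nu(\cE)$ does not depend on the generators $\theta_l$.
\end{Lemma}

\begin{proof}
Put $\lambda=\nu(\cE)=\min_l\bnu(\theta_l)$. Write $\theta\in B_0$ as $g+\theta'$, with $g\in S$ and $\theta'\in(\theta_1,\ldots,\theta_r)B$. Then $\bnu(\theta')\geq\lambda$. Since $mg=-\Tr\theta'$, also $\nu(g)\geq\lambda$.
\end{proof}

\begin{Lemma}\label{lem:mult}
Suppose that $S$ is local with residue field $k$, and let $\eta$ be a maximal ideal of $B$. Then the multiplicity of $B_\eta$ is at most $m$, with equality if and only if $\ord\cE\geq1$. In that case $B$ is local, $\eta$ is generated by $\fm_S$ and the $\theta_l$, and $\fm_SB$ is a reduction of $\eta$.
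\end{Lemma}

\begin{proof}
Zariski's formula gives $\sum_\eta e(\fm_SB_\eta)=m$. By Rees's theorem \cite[Theorem 11.3.1]{SH}, it follows that $e(B_\eta)\leq m$, with equality if and only if $B$ is local and $\eta=\overline{\fm_SB}$.

Suppose that equality holds, and let $\gamma\in k$ be the residue of $\theta_l$. Then $\theta_l-\gamma\in\overline{\fm_SB}$, so $c_j(\theta_l-\gamma)\in\fm_S^j$ for all $j$. The case $j=1$ gives $\gamma=0$, and hence $\ord\cE\geq1$.

Conversely, if $\ord\cE\geq1$, then every $\theta_l$ lies in $\overline{\fm_SB}$. So this ideal is the only maximal ideal of $B$, and it is generated by $\fm_S$ and the $\theta_l$.
\end{proof}

\begin{Par}\label{par:charts}\textbf{Transversal projections.}
Let $\xi$ be a point of multiplicity $m$ on a variety $X$ of dimension $d$. There are an affine \'etale neighbourhood $U$ of $\xi$ and a finite morphism
$$\beta:U\longrightarrow V$$
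onto a smooth irreducible variety, such that $\cO(U)$ is a cover of degree $m$ of $\cO(V)$; see \cite[Introduction]{V}. We call $\beta$ a \textit{transversal projection}. By Lemma \ref{lem:mult}, the points of multiplicity $m$ of $U$ form the set $\beta^{-1}(\Sing\cE)$, and each of them is alone in its fiber.

The ring $R=\widehat{\cO}_{X,\xi}$ is reduced and equidimensional. A \textit{transversal system} at $\xi$ is a sequence $x=(x_1,\ldots,x_d)$ generating a reduction of the maximal ideal of $R$. Then $R$ is a cover of degree $m$ of $k[[x]]$, and we denote its elimination algebra by $\cE_x$. Any regular system of parameters of $\widehat{\cO}_{V,\beta(\xi)}$ is a transversal system, and for it we may take as $\cE_x$ the extension of $\cE$.
\end{Par}

\section{Arc spaces and Nash multiplicity sequences}

\subsection{The persistence of an arc}

Keep the notation of \ref{par:charts}. An \textit{arc through $\xi$} is a local homomorphism of $k$-algebras $\varphi:R\to k[[t]]$. Its graph is an arc in $X_0=X\times\mathbb{A}^1$ through $\xi_0=(\xi,0)$. Define $X_{n+1}$ inductively as the blow up of $X_n$ at $\xi_n$, and $\xi_{n+1}$ as the origin of the lifted graph. The \textit{Nash multiplicity sequence} of $\varphi$ is $m_n=\mult_{\xi_n}X_n$.

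\begin{Def}\cite{BEP}
The \textit{persistence} $\rho(\varphi)$ is the least $n$ such that $m_n<m_0$. It is $\infty$ if there is no such $n$.
\end{Def}

\subsection{Computation from a projection}

Fix a transversal system $x$, and put $S=k[[x]]$. For $f\in S$ and $n\geq1$, let
$$\mu_n(f)=\ord_t f\big(\varphi(x_1)+t^nu_1,\ldots,\varphi(x_d)+t^nu_d\big),$$
where the $u_i$ are indeterminates. This is the restriction to $S$ of the monomial valuation of $S[[t]]$ that gives $t$ the value $1$ and each $x_i-\varphi(x_i)$ the value $n$. In particular $\mu_n(f)/n$ does not increase with $n$.

The next statement is a variant of the computation of the persistence in \cite{BEP}. We need it for every transversal system, so we give a proof.

\begin{Prop}\label{prop:pers}
For $n\geq1$, we have $\rho(\varphi)\geq n$ if and only if $\mu_n(\cE_x)\geq n$.
\end{Prop}

\begin{proof}
Write $R=S[\theta_1,\ldots,\theta_r]$ with $\Tr\theta_l=0$. For $n\geq0$, put
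$$S_n=k\big[\big[t,\ (x_1-\varphi(x_1))/t^n,\ldots,(x_d-\varphi(x_d))/t^n\big]\big],$$
$$B_n=S_n[\theta_1/t^n,\ldots,\theta_r/t^n]\subset R\otimes_S\mathrm{Frac}(S_n).$$
The order function of $S_n$ restricts to $\mu_{n+1}$ on $S$. The elements $\theta_l/t^n$ have trace zero, and $c_j(\theta_l/t^n)=c_j(\theta_l)/t^{nj}$. So, whenever $B_n$ is finite over $S_n$, Lemma \ref{lem:mult} shows that its local rings have multiplicity at most $m$, and that any given one has multiplicity $m$ if and only if
\begin{equation}\label{eq:step}
\mu_{n+1}(\cE_x)\geq n+1.
\end{equation}

The ring $B_0=R[[t]]$ is the completed local ring of $X_0$ at $\xi_0$. Suppose that $B_n$ is finite over $S_n$, is the completed local ring of $X_n$ at $\xi_n$, and has multiplicity $m$. Its maximal ideal is then generated by $\fm_{S_n}$ and the $\theta_l/t^n$. The function $t$ has order one along the graph, so $\xi_{n+1}$ lies in the $t$-chart of the blow up. The ring of this chart is generated over $S_n[\fm_{S_n}/t]$ by the elements $\theta_l/t^{n+1}$, which are integral by (\ref{eq:step}). Completing the base at the image of $\xi_{n+1}$ gives the finite $S_{n+1}$-algebra $B_{n+1}$. One of its local factors is the completed local ring at $\xi_{n+1}$.

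Hence $m_{n+1}\leq m$, with equality if and only if $\mu_{n+2}(\cE_x)\geq n+2$. In case of equality $B_{n+1}$ is local, and the induction continues. We conclude that $\rho(\varphi)\geq n$ if and only if $\mu_i(\cE_x)\geq i$ for $i=1,\ldots,n$. The last of these inequalities implies the others.
\end{proof}

\section{Centers attached to Nash multiplicity sequences}

\subsection{Admissible systems}

In this section $\xi\in X$ is a point of multiplicity $m$, and $R=\widehat{\cO}_{X,\xi}$.

\begin{Def}\label{def:adm}
A \textit{weighted system} at $\xi$ is a pair $(x,a)$, where $x$ is a transversal system and $a$ is an exponent vector with $a_1\geq1$. Its order along an arc $\varphi$ is
$$J_{x,a}(\varphi)=\min_i\ a_i\cdot\ord_t\varphi(x_i).$$
The system is \textit{admissible} if $\rho(\varphi)\geq\lfloor J_{x,a}(\varphi)\rfloor$ for every arc $\varphi$ through $\xi$. With the notation of \ref{par:weights}, its \textit{center} consists of the vector $a$ and the ideal
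$$\fa(x,a)=\overline{\big(x_1^{q/w_1},\ldots,x_c^{q/w_c}\big)}\subset R.$$
If all entries of $a$ are infinite, we put $\fa(x,a)=0$.
\end{Def}

The exponents $q/w_i$ are proportional to the $a_i$. By the valuative criterion for integral dependence, $(x,a)$ and $(x',a)$ have the same center if and only if the ideals $(x_i^{Da_i})_{i\leq c}$ and $(x_i'^{\,Da_i})_{i\leq c}$ have the same integral closure, where $D$ is any positive integer with all $Da_i$ integers for $i\leq c$. In that case $J_{x,a}=J_{x',a}$. So admissibility depends only on the center.

We will use two facts about arcs. First, every arc of $k[[x]]$ lifts to $R$ after a substitution $t\mapsto t^e$, by Puiseux's theorem. Second, for $\theta\in R$,
$$\bnu_{x,a}(\theta)\geq1\quad\Longrightarrow\quad\ord_t\varphi(\theta)\geq J_{x,a}(\varphi).\eqno(*)$$
Indeed, every monomial of $c_j(\theta)$ then has order at least $jJ_{x,a}(\varphi)$ along $\varphi$, and $\theta$ is a root of its characteristic polynomial.

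\begin{Prop}\label{prop:adm}
A weighted system $(x,a)$ is admissible if and only if $\nu_{x,a}(\cE_x)\geq1$.
\end{Prop}

\begin{proof}
Suppose that $\nu_{x,a}(\cE_x)\geq1$, and let $n\leq J_{x,a}(\varphi)$ be a positive integer. Since $a_i\geq1$, the series $\varphi(x_i)+t^nu_i$ has order at least $n/a_i$. Hence $\mu_n(\cE_x)\geq n$, and $\rho(\varphi)\geq n$ by Proposition \ref{prop:pers}.

Suppose now that $(x,a)$ is admissible and that $\nu_{x,a}(f)<j$ for some generator $fW^j$ of $\cE_x$. Both conditions persist if we replace $a$ by $a^{(N)}$ with $N$ large, so we may assume that $a$ is finite. Choose $n\geq1$ with all $n/a_i$ integers, and choose $\lambda\in(k^*)^d$ at which the weighted initial form of $f$ does not vanish. After replacing $n$ by a multiple, there is an arc $\varphi$ of $R$ with $\varphi(x_i)=\lambda_it^{n/a_i}$. Then $J_{x,a}(\varphi)=n$, while
$$\mu_n(f)\leq\ord_t\varphi(f)=n\,\nu_{x,a}(f)<nj.$$
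So $\rho(\varphi)<n$, a contradiction.
\end{proof}

\subsection{Changing the projection}

\begin{Thm}\label{thm:move}
Let $(x,a)$ be admissible, and let $y$ be any transversal system at $\xi$. Then $k[[y]]$ has a regular system of parameters $x'$ such that $(x',a)$ and $(x,a)$ have the same center.
\end{Thm}

\begin{proof}
Let $F=\{\bnu_{x,a}\geq1\}$, a proper ideal of $R$. By Proposition \ref{prop:adm} and Lemma \ref{lem:trace}, it contains every element of trace zero over $k[[x]]$. So we can write
$$y_i=g_i(x)+\theta_i,\qquad g_i\in(x)k[[x]],\quad\theta_i\in F.$$
Let $\tau$ be the number of entries of $a$ equal to $1$. Then $x_1,\ldots,x_\tau\in F$. Define
$$\psi:k[[y]]\longrightarrow k[[x_{\tau+1},\ldots,x_d]],\qquad\psi(y_i)=g_i(0,\ldots,0,x_{\tau+1},\ldots,x_d).$$
We have $h\equiv\psi(h)$ modulo $F$ for every $h\in k[[y]]$, since this holds for the $y_i$.

\textit{Step 1: $\psi$ is surjective.} Otherwise, the linear parts of all the $g_i$ vanish at some $\lambda\in k^d\setminus\{0\}$ with $\lambda_1=\ldots=\lambda_\tau=0$. Take an arc $\varphi$ of $R$ with $\varphi(x_i)=\lambda_it^e$ for some $e\geq1$. Then $J_{x,a}(\varphi)\geq a_{\tau+1}e>e$. By $(*)$, each $\varphi(\theta_i)$ has order greater than $e$. Each $\varphi(g_i)$ has order at least $2e$. Thus all the $\varphi(y_i)$ have order greater than $e$, while some $\varphi(x_i)$ has order $e$. This is impossible, because $x_i$ is integral over $(y)R$.

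By Step 1, there is a regular system of parameters $x'$ of $k[[y]]$ with $\psi(x_i')=0$ for $i\leq\tau$ and $\psi(x'_i)=x_i$ for $i>\tau$. It satisfies
\begin{equation}\label{eq:close}
x_i'-x_i\in F,\qquad i=1,\ldots,d.
\end{equation}

\textit{Step 2: the centers agree.} Choose $D\geq1$ with $Da_1,\ldots,Da_c$ integers, and put $b=a^{(N)}$ for a large $N$. Consider the ideals
$$I_N=(x_1^{Db_1},\ldots,x_d^{Db_d})R,\qquad I'_N=(x_1'^{\,Db_1},\ldots,x_d'^{\,Db_d})R.$$
We have $\bnu_{x,b}\geq\bnu_{x,a}$ and $1\geq1/b_i$. So (\ref{eq:close}) gives $\bnu_{x,b}(x_i')\geq1/b_i$. If $h$ is one of the generators of $I'_N$, it follows that $\nu_{x,b}(c_j(h))\geq jD$. Hence $c_j(h)$ lies in $\overline{I_N^j}$ for every $j$, and so $h\in\overline{I_N}$.

Both $(x)R$ and $(x')R$ have multiplicity $m$. Therefore
$$e(I_N)=m\prod_{i=1}^d Db_i=e(I_N').$$
Since $R$ is complete and equidimensional, Rees's theorem gives $\overline{I'_N}=\overline{I_N}$.

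Let $I$ and $I'$ be generated by the first $c$ generators of $I_N$ and $I'_N$. They do not depend on $N$. We have shown that $I'\subset\overline{I+\fm_R^N}$ and $I\subset\overline{I'+\fm_R^N}$ for all large $N$. Integral dependence is tested by discrete valuations centered at $\fm_R$ \cite[Section 6.8]{SH}, so $\overline{I}=\overline{I'}$.
\end{proof}

\begin{Cor}\label{cor:local}
The exponent vectors of the admissible systems at $\xi$ have a maximum $a(\xi)$. All admissible systems with this vector have the same center. If $m\geq2$ and $\beta$ is any transversal projection, with elimination algebra $\cE$, then
$$a(\xi)=\inv_{\beta(\xi)}\cE,$$
and the center is given by any maximal $\cE$-admissible pair at $\beta(\xi)$.
\end{Cor}

\begin{proof}
If $m=1$, then $\rho=\infty$ and $a(\xi)=(\infty,\ldots,\infty)$. Let $m\geq2$. By Theorem \ref{thm:move}, every admissible center is given by a pair $(x',a)$ in $\widehat{\cO}_{V,\beta(\xi)}$. By Proposition \ref{prop:adm}, such a pair is admissible exactly when it is $\cE$-admissible. Now apply Theorem \ref{thm:ATW}(1). The maximal vector has first entry $\ord_{\beta(\xi)}\cE\geq1$, so it does come from a weighted system. Moreover, $\nu_{x',a}$ determines the center, because $\fa(x',a)$ is the integral closure of the ideal of $R$ generated by $\{\nu_{x',a}\geq q/L\}$.
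\end{proof}

\begin{Def}
We put $\inv_X(\xi)=(\mult_\xi X,\,a(\xi))$, and order these values lexicographically. The center in Corollary \ref{cor:local} is the \textit{Nash center} of $X$ at $\xi$. We write $\fa_\xi\subset\widehat{\cO}_{X,\xi}$ for its ideal.
\end{Def}

\begin{Rem}
If $(x,a)$ is admissible, then so is $(x,(a_1,\ldots,a_1))$, and the order of the latter along $\varphi$ is $a_1\ord(\varphi)$. By the main theorem of \cite{BEP}, the first entry of $a(\xi)$ is therefore Hironaka's order $\ord_\xi^{(d)}(X)$.
\end{Rem}

\subsection{Normalized weighted blow ups}

Both $\inv_X(\xi)$ and $\fa_\xi$ depend only on $\widehat{\cO}_{X,\xi}$. So they are defined, through \'etale charts, when $X$ is a reduced equidimensional Deligne--Mumford stack of finite type over $k$.

\begin{Def}\label{def:blowup}
Let $\fa\subset\cO_X$ be a coherent ideal with nowhere dense zero set, and let $q\geq1$. Let $\mathcal R$ be the integral closure of
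$$\cO_X[s,\fa s^{-q}]\subset\cO_X[s,s^{-1}]$$
in its total ring of fractions. Put
$$X_+=\Spec_X\mathcal R\setminus V(\fa s^{-q}),\qquad X'=[X_+/\mathbb{G}_m],$$
where $\mathbb G_m$ acts through the grading by the powers of $s$. We call $X'$ the \textit{normalized weighted blow up} of $X$ at $\fa^{1/q}$.
\end{Def}

Equivalently, one blows up $\fa$, takes the $q$-th root stack of the exceptional divisor, and normalizes (see \cite{QR}). Thus $X'$ is a normal Deligne--Mumford stack, proper and birational over $X$. Away from $V(\fa)$ it is the normalization of $X$.

\begin{Thm}\label{thm:main}\textbf{(Main Theorem)}
Let $X$ be a variety of dimension $d$, or a Deligne--Mumford stack as above.
\begin{enumerate}
\item The function $\inv_X$ is upper semicontinuous, and its values lie in a well ordered set that depends only on $d$. Both $\inv_X$ and the Nash centers are compatible with smooth morphisms.
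\item If $f:Y\to X$ is finite and birational, with $Y$ reduced, then $\inv_Y\leq\inv_X\circ f$.
\item Suppose that $X$ is singular, and let $\max\inv_X=(m,a)$. The locus $Z$ where this value is attained is closed and smooth. There is a unique coherent ideal $\fa$ with zero set $Z$ whose completion at each $\xi\in Z$ is $\fa_\xi$.
\item Let $q$ be attached to $a$ as in \ref{par:weights}. The normalized weighted blow up $X'$ of $X$ at $\fa^{1/q}$ satisfies $\max\inv_{X'}<\max\inv_X$.
\end{enumerate}
\end{Thm}

\section{Proof of the main result}

The statements can be checked on \'etale charts, so we may assume that $X$ is a variety.

\subsection{Semicontinuity and the global center}

\begin{Par}\label{par:setting}\textbf{Notation.}
Let $\xi$ be a singular point, and write $\inv_X(\xi)=(m,a)$. Choose a transversal projection $\beta:U\to V$ at $\xi$, with elimination algebra $\cE$. Shrink $V$ as in Theorem \ref{thm:ATW}(3), and let $x_1,\ldots,x_c\in\cO(V)$ be the functions given there. By Lemma \ref{lem:mult} and Corollary \ref{cor:local}, a point $\eta\in U$ satisfies
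\begin{equation}\label{eq:inv}
\inv_X(\eta)=(m,\inv_{\beta(\eta)}\cE)\quad\text{if }\beta(\eta)\in\Sing\cE,
\end{equation}
and has multiplicity less than $m$ otherwise.
\end{Par}

\begin{proof}[Proof of Theorem \ref{thm:main}(1) and (3)]
By (\ref{eq:inv}), we have $\inv_X\leq\inv_X(\xi)$ on the image of $U$, which is an open neighbourhood of $\xi$. On the smooth locus $\inv_X$ is constant. This proves upper semicontinuity, and shows that a maximum exists. For each $m$, the possible vectors $a$ lie in a well ordered set by Theorem \ref{thm:ATW}(2). So the same holds for the pairs $(m,a)$.

A smooth morphism is \'etale locally a projection $U\times\mathbb{A}^n\to U$. The morphism $\beta\times\mathrm{id}$ is transversal, and its elimination algebra is the pull back of $\cE$. Compatibility with smooth morphisms now follows from Theorem \ref{thm:ATW}(2) and Corollary \ref{cor:local}.

Let $\xi\in Z$. By (\ref{eq:inv}), the preimage of $Z$ in $U$ is $\beta^{-1}(C)$, where $C=\{x_1=\ldots=x_c=0\}$ is smooth. Admissibility implies that all the $c_j(\theta_l)$ vanish on $C$. So the $\theta_l$ vanish on $\beta^{-1}(C)$, and $\beta^{-1}(C)_{\mathrm{red}}\to C$ is an isomorphism. Hence $Z$ is smooth.

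Put
$$\fa_U=\overline{\big(x_1^{q/w_1},\ldots,x_c^{q/w_c}\big)\cO_U}.$$
Integral closure of ideals commutes with completion for excellent local rings. By Theorem \ref{thm:ATW}(3) and Corollary \ref{cor:local}, the completion of $\fa_U$ at each point $\eta$ over $Z$ is $\fa_\eta$. At all other points $\fa_U$ is the unit ideal. A coherent ideal is determined by its completions. So the ideals $\fa_U$, together with the unit ideal on $X\setminus Z$, agree on overlaps and descend to the required ideal $\fa$.
\end{proof}

\subsection{Finite morphisms and the drop of the invariant}

Part (2) of the Main Theorem is the case $r=1$ of the next proposition. Compare \cite{ABV} for the Rees algebras involved.

\begin{Prop}\label{prop:finite}
Let $f:Y\to X$ be a finite morphism of $d$-dimensional varieties, of degree $r$ over each component of $X$. Let $\eta\in Y$, and let $\inv_X(f(\eta))=(m,a)$. Then
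$$\inv_Y(\eta)\leq(rm,a).$$
\end{Prop}

\begin{proof}
Choose a transversal projection $\beta:U\to V$ at $f(\eta)$. Then $Y\times_XU\to V$ is a cover of degree $rm$, so $\mult_\eta Y\leq rm$. We may assume that equality holds, in which case this cover is a transversal projection at $\eta$. We may also assume that $m\geq2$, since otherwise all entries of $a$ are infinite.

By Corollary \ref{cor:local}, the Nash center of $Y$ at $\eta$ is given by a pair $(x,b)$ on $V$. Let $\theta\in\cO(U)$ have trace zero. The characteristic polynomial of $f^*\theta$ is the $r$-th power of that of $\theta$. So $f^*\theta$ has trace zero, and Lemma \ref{lem:trace} gives
$$\bnu_{x,b}(\theta)=\bnu_{x,b}(f^*\theta)\geq1.$$
Thus $(x,b)$ is admissible for $X$ at $f(\eta)$, and $b\leq a$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(4)]
Over $X\setminus Z$, the morphism $X'\to X$ is the normalization. By (2), we have $\inv_{X'}<(m,a)$ there.

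Near a point of $Z$, we use \ref{par:setting} and replace $X$ by $U$. Since $X_+\to X'$ is smooth and surjective, it suffices to prove that $\inv_{X_+}<(m,a)$. Put
$$A=\cO(V)[s,x_1',\ldots,x_c'],\qquad x'_i=x_is^{-w_i}.$$
We have $(x_i')^{q/w_i}\in\fa s^{-q}$, so $A\subset\mathcal R$. Conversely, $\cO(U)$ is integral over $A$, and so is $\fa s^{-q}$, by the description of $\fa_U$. Hence $\mathcal R$ is the integral closure of $A$ in $\cO(U)\otimes_{\cO(V)}k(V)(s)$. Moreover, $\fa s^{-q}$ and $(x_1',\ldots,x'_c)$ have the same zero set in $\Spec\mathcal R$. We obtain a cover of degree $m$,
$$\beta_+:X_+\longrightarrow V_+.$$
In particular, all points of $X_+$ have multiplicity at most $m$.

Let $\theta_l$ be the generators of trace zero that define $\cE$, and put $\theta_l'=\theta_ls^{-L}$. Then
$$c_j(\theta'_l)=c_j(\theta_l)\,s^{-Lj}.$$
By admissibility, $c_j(\theta_l)$ lies in the ideal generated by the monomials $x_1^{\alpha_1}\cdots x_c^{\alpha_c}$ with $\sum w_i\alpha_i\geq Lj$. So $c_j(\theta_l')\in A$, and therefore $\theta'_l\in\mathcal R$. The $\theta_l'$ have trace zero, and the elements $c_j(\theta_l')W^j$ generate the transform $\cE_+$ of Theorem \ref{thm:ATW}(4).

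Let $\eta\in X_+$ be a point of multiplicity $m$. Then $\beta_+$ is a transversal projection at $\eta$, and the Nash center at $\eta$ is given by a pair $(y,b)$ on $V_+$. Lemma \ref{lem:trace} applies to all elements of trace zero, so $\bnu_{y,b}(\theta'_l)\geq1$ for all $l$. This says that $(y,b)$ is $\cE_+$-admissible. Since $b_1\geq1$, we have $\beta_+(\eta)\in\Sing\cE_+$. Theorem \ref{thm:ATW}(4) now gives
$$b\leq\inv_{\beta_+(\eta)}\cE_+<a.\qedhere$$
\end{proof}

The $\theta'_l$ need not generate $\mathcal R$. The further elements brought in by the normalization only impose more conditions on an admissible pair, which is why they cannot raise the invariant.

\subsection{Consequences of the main result}

\begin{Cor}\label{cor:resolution}
Let $X$ be a variety, and let $X^{0}$ be its normalization. As long as $X^{i}$ is singular, let $X^{i+1}$ be its normalized weighted blow up as in Theorem \ref{thm:main}. Then the sequence
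$$X\longleftarrow X^{0}\longleftarrow X^{1}\longleftarrow\ldots\longleftarrow X^{n}$$
is finite, and $X^{n}$ is a smooth Deligne--Mumford stack. The morphism $X^{n}\to X$ is proper, and is an isomorphism over the smooth locus of $X$. The sequence commutes with smooth base change, up to omitting the steps that become trivial.
\end{Cor}

\begin{proof}
The values $\max\inv_{X^{i}}$ decrease strictly in a well ordered set. Each $X^i$ is normal and each center lies in its singular locus, so the smooth locus is never modified. Normalization commutes with smooth base change. Under such a base change, the center either pulls back to the center upstairs or becomes empty, by Theorem \ref{thm:main}(1).
\end{proof}

The stabilizers of $X^{n}$ are finite subgroups of $\mathbb{G}_m^n$. As in \cite{ATW}, Bergh's destackification \cite{Be} turns $X^{n}$ into a resolution by a scheme. We do not claim that the exceptional divisor of $X^n\to X$ has normal crossings.

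The effect of one step on the Nash multiplicity sequences can be measured.

\begin{Prop}\label{prop:budget}
In the situation of Theorem \ref{thm:main}(4), let $\psi$ be an arc of $X_+$ through a point of multiplicity $m$, with $0<\ord_t\psi(s)<\infty$. Let $\varphi$ be its image in $X$, and let $J(\varphi)$ be the order of the Nash center along $\varphi$. Then
$$\rho(\psi)+J(\varphi)\leq\rho(\varphi).$$
\end{Prop}

\begin{proof}
Use the notation of the proof of Theorem \ref{thm:main}(4), and put $e=\ord_t\psi(s)$. We have $x_i=s^{w_i}x'_i$, and some $\psi(x_i')$ is a unit. So $J(\varphi)=Le$. Complete $x_1,\ldots,x_c$ to parameters $x_1,\ldots,x_d$ of $V$ at the image of the origin of $\varphi$. Up to additive constants, $s,x'_1,\ldots,x'_c,x_{c+1},\ldots,x_d$ are then parameters of $V_+$ at the image of the origin of $\psi$.

Let $1\leq n\leq\rho(\psi)$. Perturb each $\varphi(x_i)$ by $t^{n+Le}u_i$, and leave $\psi(s)$ unchanged. Since $w_i\leq L$, this changes each parameter of $V_+$ by a multiple of $t^n$. By Proposition \ref{prop:pers} and Lemma \ref{lem:trace}, applied to $X_+$, the function $c_j(\theta'_l)$ has order at least $jn$ along the perturbed arc. Hence $c_j(\theta_l)=s^{Lj}c_j(\theta_l')$ has order at least $j(n+Le)$ along it. Proposition \ref{prop:pers}, applied to $X$, gives $\rho(\varphi)\geq n+Le$.
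\end{proof}

We end with the two examples mentioned in the Introduction.

\begin{Ex}\label{ex:cubic}
Let $X=\{z^3=xy^2\}$. Its normalization $Y$ is obtained by adjoining $z^2/y$, and is the cone over the twisted cubic. The embedding dimension at the origin goes up from $3$ to $4$, so the Hilbert--Samuel function increases. With both surfaces embedded in $\mathbb{A}^4$, the invariant of \cite{ATW} increases from $(1,3,3,3)$ to $(2,2,2,2)$. On the other hand, the elimination algebra of $X$ over $k[x,y]$ is generated by $xy^2W^3$, and
$$\inv_X(0)=\inv_Y(0)=(3,1,1).$$
\end{Ex}

\begin{Ex}\label{ex:nonnormal}
The surface $X=\{z^3+(x^2+y^2)z^2+x^8+y^8=0\}$ has an isolated singularity at the origin, and hence is normal there. Its elimination algebra over $k[x,y]$ has generators in degrees $2$ and $3$. Their initial forms are nonzero constant multiples of $(x^2+y^2)^2$ and $(x^2+y^2)^3$. So $\inv_X(0)=(3,2,2)$, $L=2$ and $w=(1,1)$. The substitution $x=sx'$, $y=sy'$, $z=s^2z'$ gives
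$$z'^3+(x'^2+y'^2)z'^2+s^2(x'^8+y'^8)=0.$$
This hypersurface is singular along the divisor $\{z'=s=0\}$. So the normalization in Definition \ref{def:blowup} changes the transform even though $X$ is normal at the origin.
\end{Ex}

\end{document}
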